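\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sfN}{\mathsf{N}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\defn}[1]{\emph{#1}}

\title[Polytopality of $2$-associahedra]{Polytopality of $2$-associahedra via vertex insertion and switching functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $2$-associahedron, whose vertices are the $2$-triangulations of a convex $n$-gon, exists as a convex polytope for every~$n\ge5$. This is the case $k=2$ of Jonsson's conjecture on multiassociahedra, which was known for $n\le 10$. The polytope is built by inserting the vertices of the polygon one at a time. We extend the construction to centrally symmetric $2$-triangulations, which proves the case $k=2$ of a conjecture of Soll and Welker. Finally, we answer in the negative a question of Ceballos, Padrol and Sarmiento on subdivisions of multiassociahedra, and show that for $k=2$ the multi $\nu$-Tamari complexes in their question are nevertheless dual to polytopal complexes.
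\end{abstract}

\maketitle

\section{Introduction}

A $k$-triangulation of a convex $n$-gon is a maximal set of edges among which no $k+1$ cross pairwise~\cite{CapoyleasPach,DKM,Nakamigawa,PilaudSantos}. Once the edges common to all of them are discarded, the $k$-triangulations are the facets of a simplicial sphere $\Delta_{n,k}$. For $k=1$ this sphere is dual to the associahedron~\cite{Lee}. Jonsson conjectured that it is always dual to a simple polytope $\Delta^*_{n,k}$, called the multiassociahedron or $k$-associahedron~\cite{Jonsson}. Since $\Delta_{n,k}$ is a subword complex~\cite{PilaudPocchiola,SerranoStump,Stump}, this is also a central case of Knutson and Miller's question on the polytopality of spherical subword complexes~\cite[Question~6.4]{KnutsonMiller}.

Few cases with $k\ge2$ have been realized. For $n\le 2k+3$ the sphere bounds a simplex or a cyclic polytope~\cite{PilaudSantos}. Bokowski and Pilaud realized $\Delta_{8,2}$~\cite{BokowskiPilaud}, and Crespo Ruiz and Santos realized $\Delta_{9,2}$, $\Delta_{10,2}$ and $\Delta_{10,3}$ by means of rigidity theory~\cite{CrespoSantos}. The weaker problem of finding a complete simplicial fan was solved for $n=2k+4$ by Bergeron, Ceballos and Labb\'e~\cite{BCL}, for $k=2$ and $n\le13$ by Manneville~\cite{Manneville}, and in a few further cases in~\cite{CrespoSantos}. Brick polytopes~\cite{PilaudStump} and the recent realizations of double root free subword complexes~\cite{BGS,Li} do not cover these spheres. In particular, for no fixed $k\ge2$ was even a fan known for all~$n$.

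We show that the $2$-associahedron is a polytope for every $n\ge5$ (Theorem~\ref{thm:A}). To pass from the $n$-gon to the $(n+1)$-gon, we multiply the polytope by a triangle and make $n-5$ shallow cuts. The cuts have to be tilted, and the tilts are supplied by auxiliary affine functions that we call \defn{switching functions} (Definition~\ref{def:switch}). The main point is that the new polytope carries switching functions again (Proposition~\ref{prop:stepA}), so the process can be repeated. The proof is elementary and uses no computer calculation.

Soll and Welker introduced the analogous complex of centrally symmetric $k$-triangulations, which for $k=1$ is dual to the cyclohedron, and conjectured that it is polytopal too~\cite{SollWelker}. With one more switching function, our construction proves their conjecture for $k=2$ (Theorem~\ref{thm:B}). Thus the multi-cluster complexes of Ceballos, Labb\'e and Stump~\cite{CLS} are polytopal for $k=2$ in types $A$ and $B$ (Corollary~\ref{cor:subword}).

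Our starting point was the work of Ceballos, Padrol and Sarmiento on $(k,\nu)$-Tamari complexes~\cite{CPS}. They asked whether, for a natural class of lattice paths $\nu$, the facet adjacency graph of this complex is the edge graph of a polytopal subdivision of a multiassociahedron~\cite[Question~6.2]{CPS}, as it is for $k=1$~\cite{CPSgeometry}. For $k=2$ we prove that this graph is always the edge graph of a polytopal complex (Theorem~\ref{thm:complex}), but that the requested subdivision need not exist (Theorem~\ref{thm:nosubdivision}).

\section{The $2$-associahedron and its slack systems}\label{sec:slack}

Label the vertices of a convex $n$-gon, $n\ge5$, by $1,\dots,n$ in cyclic order. An \defn{edge} is a pair $(p,q)$ with $p<q$. It is \defn{relevant} if $3\le q-p\le n-3$, and \defn{short} otherwise. A \defn{$3$-crossing} is a set of three pairwise crossing edges, that is,
\[
\{(p_1,q_1),(p_2,q_2),(p_3,q_3)\}\qquad\text{with}\qquad p_1<p_2<p_3<q_1<q_2<q_3.
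\]
All edges of a $3$-crossing are relevant.

\begin{definition}
The complex $\Delta_{n,2}$ consists of the sets of relevant edges that contain no $3$-crossing. We refer to its facets as \defn{$2$-triangulations}.
\end{definition}

We use three known facts about this complex~\cite{DKM,Nakamigawa,PilaudSantos}. Every facet has $2(n-5)$ elements. Every ridge lies in exactly two facets, which are said to differ by a \defn{flip}. Any two facets are connected by a sequence of flips.

\begin{theorem}\label{thm:A}
For every $n\ge5$, the complex $\Delta_{n,2}$ is the boundary complex of a simplicial polytope of dimension $2(n-5)$.
\end{theorem}

The proof is completed in Section~\ref{sec:proofA}. We will describe the dual simple polytope $\Delta^*_{n,2}$ by inequalities. The next lemma, a standard pseudomanifold argument, spares us from locating its vertices.

\begin{lemma}\label{lem:criterion}
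Let $\Delta$ be a simplicial complex on a finite set $E$ whose facets have $d$ elements, whose ridges lie in exactly two facets, and whose facets are connected by flips. Let $(w_e)_{e\in E}$ be affine functions on $\R^d$ such that
\[
P=\{x\in\R^d : w_e(x)\ge0\text{ for all }e\in E\}
\]
is non-empty and bounded. Suppose that $Z(x)=\{e: w_e(x)=0\}$ is a face of $\Delta$ for every $x\in P$. Then $P$ is a simple $d$-polytope, and $\Delta$ is the boundary complex of its dual.
\end{lemma}

\begin{proof}
Let $x$ be a vertex of $P$. The linear parts of the functions $w_e$ with $e\in Z(x)$ span the dual of $\R^d$, while $|Z(x)|\le d$. So they form a basis, and $Z(x)$ is a facet of~$\Delta$. Hence $P$ is $d$-dimensional and simple.

For $e\in Z(x)$, the functions indexed by $Z(x)\smallsetminus e$ vanish along an edge of $P$. As $P$ is bounded, this edge has a second vertex $x'$, and $Z(x')$ is the other facet of $\Delta$ containing $Z(x)\smallsetminus e$. The facets of the form $Z(x)$ are therefore closed under flips, so all facets of $\Delta$ are of this form.
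\end{proof}

\begin{definition}\label{def:slack}
A \defn{slack system} for the $n$-gon is a family of affine functions $w_e$ on $\R^{2(n-5)}$, indexed by all edges and with $w_e=0$ for short $e$, such that
\begin{enumerate}
\item the polyhedron $P=\{x: w_e(x)\ge0\text{ for all }e\}$ is non-empty and bounded;
\item the three functions of a $3$-crossing have no common zero in $P$.
\end{enumerate}
An edge $e$ is \defn{tight} at $x\in P$ if $w_e(x)=0$, and \defn{$\delta$-tight} if $w_e(x)\le\delta$. In particular, short edges are tight everywhere.
\end{definition}

By Lemma~\ref{lem:criterion}, it suffices to find a slack system for every $n$.

\section{The $2$-associahedron via vertex insertion}\label{sec:insertion}

In this section we insert a vertex $v=n+1$ between $n$ and $1$. Each edge $(j,v)$ will be tight only where $(j,n)$ is almost tight. This disposes of all new $3$-crossings except those that use both $n$ and $v$, namely
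\[
\{(p,q),(i,n),(j,v)\}\qquad\text{with}\qquad p<i<j<q<n.
\]
The following definition is designed to handle them.

\subsection{Switching functions}

\begin{definition}\label{def:switch}
\defn{Switching functions} for a slack system are affine functions $\psi_2,\dots,\psi_{n-2}$ with $\psi_2=\psi_{n-2}=0$ that have the following property.
\begin{itemize}
\item[(S)] Let $p<i<j<q<n$ with $(p,q)\ne(1,n-1)$. At every point of $P$ where $(p,q)$, $(i,n)$ and $(j,n)$ are tight, we have $\psi_i<0$ or $\psi_j>0$.
\end{itemize}
\end{definition}

In words: read the signs of the $\psi_j$ along the tight edges $(j,n)$. They may switch from non-negative to non-positive only in an angle that no tight relevant edge cuts across.

\begin{example}[The hexagon]\label{ex:hexagon}
The functions $w_{2,5}=y$, $w_{3,6}=z$ and $w_{1,4}=1-y-z$ form a slack system whose polytope is a triangle. Condition (S) asks that $\psi_3$ be positive where $w_{1,4}=w_{3,6}=0$ and negative where $w_{2,5}=w_{3,6}=0$. One solution is $\psi_3=y-\frac13$.
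\end{example}

\subsection{Inserting a vertex}\label{sec:construction}

Fix a slack system for the $n$-gon with switching functions, rescaled so that $|\psi_j|\le1$ on $P$. Condition (S) says that the continuous function
\[
\max\{w_{p,q},\,w_{i,n},\,w_{j,n},\,-\psi_i,\,\psi_j\}
\]
is positive on the compact set $P$. The same holds for the maximum of the three functions of a $3$-crossing. So there is a number $0<\delta<1$ such that:
\begin{itemize}
\item[(C$_\delta$)] no $3$-crossing consists of edges that are $\delta$-tight at a common point of $P$;
\item[(S$_\delta$)] for $p,i,j,q$ as in (S), wherever $(p,q)$, $(i,n)$ and $(j,n)$ are $\delta$-tight, we have $\psi_i<-\delta$ or $\psi_j>\delta$.
\end{itemize}
Put $\eps=\delta/10$ and $J=\{3,\dots,n-2\}$. Choose numbers $M_j$, then $\tau_j$, and then $\kappa_j$, for $j\in J$, such that for all $l\in J$ and all $i<j$ in $J$,
\begin{equation}\label{eq:scales}
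\begin{aligned}
&M_l\ge10, &\qquad& M_i\le\eps M_j,\\
&0<\tau_l\le \eps/M_{n-2}, && \tau_i\le\eps\tau_j,\\
&0<\kappa_i\le\eps,\quad \kappa_{n-2}=0, && \kappa_j\le\eps\tau_i\kappa_i.
\end{aligned}
\end{equation}
Thus the $M_j$ and the $\tau_j$ increase rapidly with $j$, and the $\kappa_j$ decrease rapidly.

The relevant edges of the $(n+1)$-gon are those of the $n$-gon, the two formerly short edges $(2,n)$ and $(1,n-1)$, and the edges $(j,v)$ with $j\in J$. We define functions $w'_e$ of $(x,y,z)\in\R^{2(n-5)}\times\R^2$. If $e$ is short in the $(n+1)$-gon, let $w'_e=0$. If $e$ is relevant in the $n$-gon, let $w'_e=w_e(x)$. For the remaining edges, let
\begin{equation}\label{eq:new}
\begin{aligned}
w'_{2,n}&=y,\\
w'_{1,n-1}&=1-y-z,\\
w'_{j,v}&=z+w'_{j,n}-\kappa_j\,(y-\tau_j\psi_j)\qquad(j\in J).
\end{aligned}
\end{equation}
Here and below, $\psi_j$ stands for $\psi_j(x)$. The candidates for the new switching functions are $\psi'_2=\psi'_{n-1}=0$ and
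\begin{equation}\label{eq:newpsi}
\psi'_j=\psi_j+M_j\,y-5\eps\qquad(j\in J).
\end{equation}

Let $P'$ be the polyhedron where all $w'_e$ are non-negative. Since $w'_{n-2,v}=z$, it lies in the product of $P$ with the triangle $\{y,z\ge0,\ y+z\le1\}$, so it is bounded. It is non-empty because it contains $P\times\{(0,1)\}$.

\begin{example}[The heptagon]
Start from Example~\ref{ex:hexagon} and call the new coordinates $y',z'$. Then $P'$ is a product of two triangles, cut by the single inequality
\[
z+z'\ \ge\ \kappa_3\bigl(y'-\tau_3(y-\tfrac13)\bigr).
\]
The cut removes three of the four vertices of the square $z=z'=0$ and creates eight new ones. This leaves $9-3+8=14$ vertices, one for each $2$-triangulation of the heptagon.
\end{example}

\begin{remark}
The associahedron can be built by successive truncations, or dually by stellar subdivisions~\cite{BuchstaberVolodin,Gorsky,Lee}. Our cuts play the same role, except that each is tilted so as to remove only part of a face. Hyperplanes chosen on a hierarchy of scales are familiar from the sewing constructions of neighborly polytopes~\cite{Padrol,Shemer}. For $2$-triangulations, inductions on the size of the polygon were used by Pilaud and Santos~\cite{PilaudSantos}, and by Manneville to produce his candidate rays~\cite{Manneville}. The ingredient added here is condition (S).
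\end{remark}

\subsection{Properties of the insertion and proof of Theorem~\ref{thm:A}}\label{sec:proofA}

The next two lemmas contain all the estimates that we need. Their proofs use only the formulas \eqref{eq:scales}--\eqref{eq:newpsi}, the equalities $\psi_2=\psi_{n-2}=0$, and the bounds $|\psi_j|\le1$ and $w'_e\ge0$.

\begin{lemma}\label{lem:estimates}
Let $j\in J$, and consider a point of $P'$ where $(j,v)$ is tight.
\begin{enumerate}
\item We have $z+w'_{j,n}\le2\kappa_j\le2\eps$ and $\tau_j\psi_j\le y$.
\item If $(i,n)$ is tight as well, for some $2\le i<j$, then
\[
M_j\,y\le2\eps,\qquad \psi_i\ge-2\eps,\qquad \psi_j\le2\eps.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Tightness means that $z+w'_{j,n}=\kappa_j(y-\tau_j\psi_j)$, and the right side is at most $2\kappa_j$. The left side is non-negative, which gives $\tau_j\psi_j\le y$ for $j<n-2$. For $j=n-2$ this inequality holds because $\psi_{n-2}=0$.

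(2): If $i=2$, then $y=0$ and $\psi_i=0$, and $\psi_j\le0$ by (1). Let $i\in J$. By (1) and~\eqref{eq:scales} we have $z\le2\eps\tau_i\kappa_i$. Therefore
\[
0\le w'_{i,v}=z-\kappa_i(y-\tau_i\psi_i)\le\kappa_i\bigl(\tau_i(\psi_i+2\eps)-y\bigr),
\]
so that $0\le y\le\tau_i(\psi_i+2\eps)$. This gives $\psi_i\ge-2\eps$ and $y\le2\tau_i$. It follows that $M_jy\le2\eps$, and by (1) that $\psi_j\le2\tau_i/\tau_j\le2\eps$.
\end{proof}

\begin{lemma}\label{lem:signs}
The following hold at every point of $P'$, for all $j\in J$ and $2\le i<j$.
\begin{enumerate}[(a)]
\item If $(i,n)$ and $(j,v)$ are tight, then $\psi'_j<0$.
\item If $(1,n-1)$ and $(j,v)$ are tight, then $\psi'_j>0$.
\item If $\psi_j>\delta$, then $\psi'_j>0$.
\item If $\psi_i<-\delta$, then $\psi'_i<0$ or $\psi'_j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a): By Lemma~\ref{lem:estimates}(2), $\psi'_j\le2\eps+2\eps-5\eps<0$.

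(b): By Lemma~\ref{lem:estimates}(1), $y=1-z\ge\frac45$. So $\psi'_j\ge-1+8-\frac12>0$.

(c): We have $\psi'_j>10\eps-5\eps>0$.

(d): Here $i\in J$, since $\psi_2=0$. If $\psi'_i\ge0$, then $M_iy>10\eps$. Hence $M_jy>10$ and $\psi'_j>0$.
\end{proof}

\begin{proposition}\label{prop:stepA}
The functions $w'_e$ form a slack system for the $(n+1)$-gon, and the $\psi'_j$ are switching functions for it.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:estimates}(1), if $(j,v)$ is tight at $(x,y,z)\in P'$ and $j\in J$, then $(j,n)$ is $\delta$-tight at $x$. Also, $(2,n)$ is tight at every $x\in P$, since it is short in the $n$-gon.

\emph{No $3$-crossing is tight:}
Suppose that the edges of a $3$-crossing are tight at $(x,y,z)\in P'$. If $n$ and $v$ are not both among its six endpoints, then replacing $v$ by~$n$ gives a $3$-crossing of the $n$-gon that is $\delta$-tight at $x$. This contradicts (C$_\delta$).

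So the $3$-crossing is $\{(p,q),(i,n),(j,v)\}$ with $p<i<j<q<n$. If $(p,q)=(1,n-1)$, then parts (a) and (b) of Lemma~\ref{lem:signs} contradict each other. Otherwise (S$_\delta$) gives $\psi_i<-\delta$ or $\psi_j>\delta$, and both are excluded by Lemma~\ref{lem:estimates}(2).

\emph{Condition {\rm(S)} is preserved:}
Let $p<i<j<q\le n$ with $(p,q)\ne(1,n)$, and suppose that $(p,q)$, $(i,v)$ and $(j,v)$ are tight at a point of $P'$. We must show that $\psi'_i<0$ or $\psi'_j>0$.

If $q=n$, then $p\ge2$ and $i\in J$. Lemma~\ref{lem:signs}(a), applied to $(p,n)$ and $(i,v)$, gives $\psi'_i<0$. If $(p,q)=(1,n-1)$, then Lemma~\ref{lem:signs}(b) gives $\psi'_j>0$. In all other cases (S$_\delta$) gives $\psi_i<-\delta$ or $\psi_j>\delta$, and we conclude by Lemma~\ref{lem:signs}(c) and~(d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The pentagon has no relevant edges. The zero functions on the point $\R^0$ form a slack system for it, and condition (S) is empty. By Proposition~\ref{prop:stepA}, every $n$-gon with $n\ge5$ has a slack system with switching functions. Now apply Lemma~\ref{lem:criterion}.
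\end{proof}

\begin{remark}
For $k\ge3$ one can still multiply by a $k$-simplex and cut. However, we have not found a substitute for (S) that survives the insertion, and we claim nothing about $\Delta_{n,k}$ in that range.
\end{remark}

\section{The $2$-associahedron of type $B$}\label{sec:B}

Let $n=2h$ with $h\ge3$. The \defn{antipode} of a vertex or an edge is its image under the half-turn $j\mapsto j+h \pmod n$.

\begin{definition}[\cite{SollWelker}]
The vertices of the complex $\Delta^B_{n,2}$ are the orbits of relevant edges under the half-turn. A set of orbits is a face if its union contains no $3$-crossing.
\end{definition}

This complex is a spherical subword complex whose facets have $2(h-2)$ elements~\cite{CLS,SollWelker}. Hence it is a shellable sphere~\cite{KnutsonMiller}, and Lemma~\ref{lem:criterion} applies to it.

\begin{theorem}\label{thm:B}
For every $h\ge3$, the complex $\Delta^B_{2h,2}$ is the boundary complex of a simplicial polytope of dimension $2(h-2)$.
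\end{theorem}

The proof, given in Section~\ref{sec:proofB}, inserts two antipodal vertices at once. The new diameter needs a switching function of its own.

\subsection{Inserting two antipodal vertices}

A \defn{symmetric slack system} is defined as in Definition~\ref{def:slack}, except that the functions live on $\R^{2(h-2)}$ and that antipodal edges receive the same function.

\begin{definition}\label{def:switchB}
\defn{Symmetric switching functions} are functions $\psi_2,\dots,\psi_{n-2}$ as in Definition~\ref{def:switch}, together with an affine function $\chi$ such that the following hold at every point of $P$ where the diameter $(h,n)$ is tight.
\begin{itemize}
\item[(B1)] If $p<h<j<q<n$, the edge $(p,q)$ is relevant and tight, and $(j,n)$ is tight, then $\chi<0$ or $\psi_j>0$.
\item[(B2)] If $p<h<q<n$ and $(p,q)$ is relevant and tight, then $\psi_h<0$ or $\chi>0$.
\item[(B3)] If $2\le i<h<j<i+h$ and both $(i,n)$ and $(j,n)$ are tight, then $\psi_i<0$ or $\psi_h>0$ or $\chi<0$ or $\psi_j>0$.
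\end{itemize}
\end{definition}

\begin{example}\label{ex:hexagonB}
The relevant edges of the hexagon are diameters, so the slack system of Example~\ref{ex:hexagon} is symmetric. Take $\psi_3=y-\frac13$ and $\chi=y-\frac23$. On the side $w_{3,6}=0$ of the triangle, both functions are negative where $(2,5)$ is tight and positive where $(1,4)$ is tight. This gives (B1) and (B2). Condition (B3) holds because $\chi<\psi_3$.
\end{example}

Fix a symmetric slack system with symmetric switching functions, all bounded by~$1$ in absolute value on $P$. By compactness, we can choose $\delta$ so that, besides (C$_\delta$) and (S$_\delta$), we have the conditions (B1$_\delta$)--(B3$_\delta$) obtained by replacing ``tight'', ``$<0$'' and ``$>0$'' with ``$\delta$-tight'', ``$<-\delta$'' and ``$>\delta$''.

Insert a vertex $v$ after $n$ and its antipode $u$ after $h$. We keep the old labels, so the vertices of the new polygon are ordered as
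\[
1<\dots<h<u<h+1<\dots<n<v.
\]
Let $J=\{3,\dots,n-2\}\cup\{u\}$ and $\psi_u=\chi$, and choose constants as in~\eqref{eq:scales}. Up to antipodes, the edges that become relevant are $(2,n)$, $(1,n-1)$ and the edges $(j,v)$ with $j\in J$. Define their functions by~\eqref{eq:new}, and give the same functions to their antipodes. The formula for $w'_{u,v}$ makes sense because $w'_{u,n}=w'_{h,v}$. Define $\psi'_j$ by~\eqref{eq:newpsi}, and again put $\psi'_2=\psi'_{n-1}=0$.

As before, $P'$ is non-empty and bounded. Lemmas~\ref{lem:estimates} and~\ref{lem:signs} hold with the same proofs, where $i$ and $j$ may now equal $u$.

The \defn{shadow} of a vertex or an edge is obtained by replacing $u$ with $h$ and $v$ with~$n$. If an edge is tight at $(x,y,z)\in P'$ and its shadow is an edge, then the shadow is $\delta$-tight at~$x$. This is trivial if the shadow is short or is the edge itself. For an edge with exactly one endpoint in $\{u,v\}$, it follows from Lemma~\ref{lem:estimates}(1) and symmetry. For the diameter $(u,v)$, that lemma gives $w'_{h,v}\le2\eps$, and then~\eqref{eq:new} gives $w_{h,n}\le4\eps$.

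The next lemma takes the place of (S$_\delta$). Note that $(h-1,h+1)$ is the antipode of $(1,n-1)$.

\begin{lemma}\label{lem:keyB}
Let $p<i<j<q<n$ be vertices of the new polygon with
\[
(p,q)\notin\{(1,n-1),(h-1,h+1)\}\qquad\text{and}\qquad(p,i)\ne(h,u).
\]
At a point of $P'$ where $(p,q)$, $(j,v)$ and at least one of $(i,n)$ and $(i,v)$ are tight, we have $\psi_i<-\delta$ or $\psi_j>\delta$.
\end{lemma}

\begin{proof}
The shadows of $(p,q)$, $(i,n)$ and $(j,n)$ are $\delta$-tight. There are four cases.

If $i=u$, then $p<h$, and the claim is (B1$_\delta$).

If $j=u$, then $p<h<q$ and $(p,q)$ is relevant in the $n$-gon. By (B2$_\delta$), either $\psi_u>\delta$ and we are done, or $\psi_h<-\delta$. The latter is the claim when $i=h$. When $i<h$, it yields $\psi_i<-\delta$ by (S$_\delta$) applied to $p<i<h<q$.

If $(j,q)=(h,u)$, put $l=p+h$, so that $h<l<i+h$ and $l\in J$. The antipodes $(l,v)$ of $(p,u)$ and $(u,n)$ of $(h,v)$ are tight. Lemma~\ref{lem:estimates}(2) gives $\chi\ge-2\eps$ and $\psi_l\le2\eps$. So (B3$_\delta$), applied to $i<h<l$, gives $\psi_i<-\delta$ or $\psi_h>\delta$.

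In the remaining case $u\notin\{i,j\}$ and the vertices $p,i,j,q$ have distinct shadows. The claim is (S$_\delta$) for these shadows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}

\begin{proposition}\label{prop:stepB}
The functions $w'_e$ form a symmetric slack system for the $(n+2)$-gon, and this system has symmetric switching functions.
\end{proposition}

\begin{proof}
\emph{No $3$-crossing is tight:}
Suppose that one is tight at a point of $P'$. By (C$_\delta$), its six endpoints cannot have distinct shadows. Passing to the antipode if necessary, we may assume that it is $\{(p,q),(i,n),(j,v)\}$ with $p<i<j<q<n$. If $(p,i)=(h,u)$, then its antipode $\{(j-h,u),(q-h,n),(h,v)\}$ has the same form, so we may also assume that $(p,i)\ne(h,u)$.

If $(p,q)$ is $(1,n-1)$ or its antipode, then parts (a) and (b) of Lemma~\ref{lem:signs} contradict each other. Otherwise Lemma~\ref{lem:keyB} contradicts Lemma~\ref{lem:estimates}(2).

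\emph{Condition {\rm(S)} is preserved:}
Let $p<i<j<q\le n$ with $(p,q)\ne(1,n)$, and let $(p,q)$, $(i,v)$ and $(j,v)$ be tight. If $q=n$, then $\psi'_i<0$ by Lemma~\ref{lem:signs}(a). The same holds if $(p,i)=(h,u)$, because the antipode $(q-h,n)$ of $(p,q)$ is tight and $2\le q-h<u$. If $(p,q)$ is $(1,n-1)$ or its antipode, then $\psi'_j>0$ by Lemma~\ref{lem:signs}(b). In all other cases, Lemma~\ref{lem:keyB} and Lemma~\ref{lem:signs}(c),(d) give $\psi'_i<0$ or $\psi'_j>0$.

\emph{The function for the next diameter:}
We will take
\[
\chi'=\psi'_u-\theta\,(\psi'_h+\eta)
\]
with small $\eta,\theta>0$. Consider two compact sets of points of $P'$ at which $(u,v)$ is tight.
\begin{itemize}
\item $K_2$ consists of those where $\psi'_u\ge0$ and some relevant edge $(p,q)$ with $p<u<q\le n$ is tight.
\item $K_3$ consists of those where $\psi'_u\le0$ and, for some $2\le i<u<j<i+h$, the edges $(i,v)$ and $(j,v)$ are tight and $\psi'_i\ge0\ge\psi'_j$.
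\end{itemize}
For the new polygon, (B2) says that $\chi'>0$ on $K_2$, and (B3) says that $\chi'<0$ on~$K_3$. We first look at the points of these sets where $\psi'_u=0$.

At such a point of $K_2$ we claim that $\psi'_h<0$. Lemma~\ref{lem:signs}(a) rules out $q=n$. It also rules out $p=h$, since then $(q-h,n)$ would be tight with $2\le q-h<u$. Lemma~\ref{lem:signs}(b) rules out that $(p,q)$ is $(1,n-1)$ or its antipode. So $(p,q)$ is relevant in the $n$-gon and $p<h<q<n$. By (B2$_\delta$), $\psi_h<-\delta$ or $\psi_u>\delta$. As $\psi'_u=0$, Lemma~\ref{lem:signs}(c) excludes the second option, and Lemma~\ref{lem:signs}(d) gives $\psi'_h<0$.

At such a point of $K_3$ we claim that $\psi'_h\ge0$. This is part of the definition if $i=h$. If $i<h$, then (B3$_\delta$) gives $\psi_i<-\delta$, $\psi_h>\delta$, $\psi_u<-\delta$ or $\psi_j>\delta$. Since $\psi'_i\ge0$ and $\psi'_u=0$, the first, third and fourth options each force $\psi'_j>0$ by Lemma~\ref{lem:signs}(c),(d), which is false. Hence $\psi_h>\delta$, and $\psi'_h>0$.

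By compactness we can choose $\eta>0$ such that, where $\psi'_u=0$, the function $\psi'_h+\eta$ is negative on $K_2$ and positive on $K_3$. Now, if $f$ and $g$ are continuous on a compact set, with $f\ge0$ everywhere and $g>0$ at the zeros of $f$, then $f+\theta g>0$ for all small $\theta>0$. Applying this on $K_2$ and on $K_3$ gives (B2) and (B3) for all small $\theta>0$.

Finally, (B1) with $\psi'_u$ in place of $\chi'$ is the case $i=u$ of (S), which we have proved. It states that finitely many continuous functions are positive on $P'$, so it remains true for $\chi'$ when $\theta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Start from Example~\ref{ex:hexagonB}, iterate Proposition~\ref{prop:stepB}, and apply Lemma~\ref{lem:criterion}.
\end{proof}

For a Coxeter element $c$ of a finite Coxeter group, the \defn{multi-cluster complex} is the subword complex $\mathcal{SC}(\mathbf c^k\mathbf w_\circ(\mathbf c),w_\circ)$, where $\mathbf w_\circ(\mathbf c)$ is the $c$-sorting word of the longest element $w_\circ$. For $k=2$ and any $c$, it is isomorphic to $\Delta_{n,2}$ in type $A_{n-5}$ and to $\Delta^B_{2h,2}$ in type $B_{h-2}$~\cite{CLS}. Our two theorems can therefore be restated as follows.

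\begin{corollary}\label{cor:subword}
In types $A$ and $B$ of any rank, the multi-cluster complexes with $k=2$ are polytopal.
\end{corollary}

\section{Realizations of multi $\nu$-Tamari complexes}\label{sec:nu}

Let $\nu$ be a lattice path with north steps $\sfN$ and east steps $\sfE$. Let $F_\nu$ be the part of its bounding rectangle that is weakly above it, and $A_\nu$ the set of lattice points of~$F_\nu$. Two points of $A_\nu$ are \defn{incompatible} if one is strictly northeast of the other and the rectangle they span is contained in $F_\nu$. A \defn{$(k,\nu)$-tree} is a maximal subset of $A_\nu$ with no $k+1$ pairwise incompatible points, and these trees are the facets of the \defn{$(k,\nu)$-Tamari complex}~\cite{CPS}. They all have the same size~\cite{Jonsson,SerranoStump}. Let $G_{k,\nu}$ be the graph that joins two trees when they differ in a single point.

Call $\nu$ \defn{$k$-admissible} if $\nu=\sfE^k\mu\sfN^k$, where $\mu$ neither contains $\sfN\sfN$ nor ends with~$\sfN$. Write $m$ for the number of north steps of $\mu$. Question~6.2 of~\cite{CPS} asks whether, for such paths, $G_{k,\nu}$ is the edge graph of a polytopal subdivision of $\Delta^*_{m+2k+2,k}$. The answer is yes for $k=1$~\cite{CPSgeometry} and for $m=0$~\cite[Proposition~6.1]{CPS}.

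\subsection{Polytopal complexes}

\begin{theorem}\label{thm:complex}
Let $\nu$ be $2$-admissible with $n-4$ east steps. Then $G_{2,\nu}$ is the edge graph of a polytopal complex formed by faces of $\Delta^*_{n,2}$.
\end{theorem}

\begin{proof}
From top to bottom, the rows of $A_\nu$ have sizes
\[
n-3=\lambda_1=\lambda_2=\lambda_3>\lambda_4>\dots>\lambda_{m+3}\ge3.
\]
Put $p_1=1$, $p_2=2$, and $p_r=n-\lambda_r$ for $r\ge3$, so that $p_1<p_2<\dots<p_{m+3}$. Send the point of row $r$ with abscissa $a\in\{0,\dots,\lambda_r-1\}$ to the edge $(p_r,n-a)$. This is a bijection from $A_\nu$ to the set $E_\nu$ of edges $(p_r,q)$ with $q\ge4$.

Consider the points sent to $(p,q)$ and $(p',q')$, where $p<p'$. They are incompatible exactly when $q<q'$ and the southeast corner of their rectangle is in $A_\nu$. The second condition means that $p'<q$. So incompatible points correspond to crossing edges.

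The points sent to short edges thus lie in every tree. The $2(n-5)$ relevant edges at the vertices $1$ and $2$ belong to $E_\nu$ and form a $2$-triangulation. Since all trees have the same size, the relevant edges of every tree form a $2$-triangulation. Conversely, every $2$-triangulation contained in $E_\nu$ comes from a tree.

Now take the faces of $\Delta^*_{n,2}$ that are disjoint from all facets indexed by edges outside $E_\nu$. They form a polytopal complex. Its vertices are the $2$-triangulations contained in $E_\nu$, and its edges are the flips between them.
\end{proof}

\subsection{An obstruction to subdivisions}

\begin{theorem}\label{thm:nosubdivision}
For the $2$-admissible path $\nu=\sfE^3\sfN\sfE\sfN^2$, which has $m=1$, the graph $G_{2,\nu}$ is not the edge graph of a polytopal subdivision of any realization of~$\Delta^*_{7,2}$.
\end{theorem}

We first record how the degree of a vertex limits its position.

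\begin{lemma}\label{lem:degrees}
Let $G$ be the edge graph of a polytopal subdivision of a simple $4$-polytope~$Q$, and let $T$ be a vertex of $G$.
\begin{enumerate}
\item If $T$ has degree $4$, then it is a vertex of $Q$, and every edge of $G$ at $T$ runs along an edge of $Q$.
\item Let $T$ be in the relative interior of an edge $g$ of $Q$. Then two edges of $G$ at~$T$ run along $g$, and each of the three $2$-faces through $g$ contains at least one further edge at $T$. If $T$ has degree $5$, each of these faces contains exactly one, and there are no other edges at $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be in the relative interior of an $r$-face $F$ of $Q$. The subdivision restricts to a subdivision of every face. So each of the $4-r$ faces of dimension $r+1$ through~$F$ contains an edge of $G$ at $T$ that leaves $F$. If $r\ge1$, the edges at $T$ inside $F$ positively span an $r$-dimensional space, so there are at least $r+1$ of them, and $T$ has degree at least $5$. Both claims follow.
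\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nosubdivision}]
Write $pq$ for the edge $(p,q)$. By the proof of Theorem~\ref{thm:complex}, $G=G_{2,\nu}$ is the flip graph of the $2$-triangulations of the octagon that avoid~$58$. By maximality, each of them contains a \defn{blocking pair} $\{i6,j7\}$ with $i<j\le4$, which forms a $3$-crossing with~$58$. Flipping one of its six edges produces $58$ exactly when that edge belongs to all its blocking pairs. So its degree in $G$ is six minus the number of such edges.

The table lists $14$ vertices of $G$ with a single blocking pair, and hence of degree~$4$.
\[
\begin{array}{c|l|l}
\text{blocking pair}&\text{further edges}&\text{omit one of}\\\hline
16,\,27&14,\,15,\,25,\,26,\,36&14,\,25,\,36\\
16,\,37&14,\,15,\,25,\,36,\,38&14,\,25\\
16,\,47&14,\,15,\,25,\,38,\,48&14,\,25,\,38\\
26,\,37&25,\,27,\,36,\,38&\text{(omit nothing)}\\
26,\,47&14,\,25,\,27,\,38,\,48&14,\,38\\
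36,\,47&14,\,27,\,37,\,38,\,48&14,\,27,\,38
\end{array}
\]
We need six of these, called $C_0,\dots,C_5$, and five other vertices of $G$:
\begin{align*}
C_0&=\{14,25,26,27,47,48\}, & T_1&=\{14,16,25,26,47,48\},\\
C_1&=\{14,15,16,25,47,48\}, & T_2&=\{14,26,27,36,47,48\},\\
C_2&=\{14,27,36,37,47,48\}, & T_3&=\{14,16,25,26,27,47\},\\
C_3&=\{14,15,16,25,26,27\}, & U&=\{14,16,26,36,47,48\},\\
C_4&=\{25,26,27,38,47,48\}, & V&=\{14,16,26,27,36,47\},\\
C_5&=\{14,15,16,26,27,36\}.
\end{align*}
The vertices $T_1$, $T_2$ and $U$ have degree $5$, and $V$ has degree $6$. The graph $G$ contains the paths $C_0T_iC_i$ for $i=1,2,3$, and the edges
\[
C_0C_4,\quad C_3C_5,\quad VC_5,\quad VT_2,\quad VT_3,\quad UT_1,\quad UT_2,\quad UV.
\]

Suppose that $G$ is the edge graph of a subdivision of a realization $Q$ of $\Delta^*_{7,2}$. This is a simple $4$-polytope with $14$ vertices, so by Lemma~\ref{lem:degrees}(1) its vertices are exactly those in the table. The same lemma shows that the four edges of $Q$ at~$C_0$ are $C_0C_1,\dots,C_0C_4$, and that $T_1,T_2,T_3$ are the only vertices of $G$ in their relative interiors. It also shows that $C_3C_5$ is an edge of $Q$, and that $V$ lies in the relative interior of an edge $g$ of $Q$ with endpoint~$C_5$.

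Let $X$ be the $2$-face of $Q$ spanned by $C_3C_0$ and $C_3C_5$. Since $C_0C_5$ is not an edge of $Q$, no other $2$-face contains both $C_0$ and $C_5$.

\emph{The edges at $V$:}
By Lemma~\ref{lem:degrees}(2), the edge $VT_2$ lies in a $2$-face through $C_0C_2$. This face contains $V$, hence $g$, hence $C_5$, so it is $X$. Thus $VT_2$ and $VT_3$ both lie in $X$, and neither runs along $g$. Two of the other four edges at $V$ run along $g$, and the last two must lie in the other two $2$-faces through $g$. So every edge of $G$ at $V$ lies in a $2$-face through~$g$.

\emph{The position of $U$:}
By Lemma~\ref{lem:degrees}(2), the edge $UT_i$ lies in a $2$-face through $C_0C_i$, for $i=1,2$. Both faces contain $C_0$ and $U$, and $U$ is on no edge of $Q$ at $C_0$. So they are the same face $Y$. We have $Y\ne X$, because the edges of $X$ at $C_0$ are $C_0C_2$ and $C_0C_3$. If $U$ were on an edge of $Y$, then $UT_1$ and $UT_2$ would both leave that edge inside $Y$, which is impossible as $U$ has degree $5$. Hence $U$ is in the relative interior of~$Y$.

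The edge $UV$ lies in a $2$-face through $g$, and this face must be $Y$. So $Y$ contains both $C_0$ and $C_5$, which contradicts $Y\ne X$.
\end{proof}

Our realizations rely on the polygon models, in which all minimal non-faces are visible as $3$-crossings. We do not know whether the restriction to types $A$ and $B$ in Corollary~\ref{cor:subword} is necessary.

\begin{question}
Can switching functions be described in terms of root systems, so as to realize the multi-cluster complex with $k=2$ for every finite Coxeter group?
\end{question}

\begin{thebibliography}{99}

\bibitem{BCL} N.~Bergeron, C.~Ceballos, and J.-P.~Labb\'e. Fan realizations of type $A$ subword complexes and multi-associahedra of rank 3. \emph{Discrete Comput. Geom.}, 54:195--231, 2015.

\bibitem{BokowskiPilaud} J.~Bokowski and V.~Pilaud. On symmetric realizations of the simplicial complex of 3-crossing-free sets of diagonals of the octagon. In \emph{Proc. 21st Canadian Conference on Computational Geometry}, pages 41--44, 2009.

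\bibitem{BGS} L.~Bossinger, M.~Gorsky, and J.~Simental. Torus actions on compactified braid varieties and polytopality of subword complexes. arXiv:2609.12414, 2026.

\bibitem{BuchstaberVolodin} V.~M.~Buchstaber and V.~D.~Volodin. Combinatorial 2-truncated cubes and applications. In \emph{Associahedra, Tamari Lattices and Related Structures}, volume 299 of \emph{Progr. Math.} Birkh\"auser, 2012.

\bibitem{CapoyleasPach} V.~Capoyleas and J.~Pach. A Tur\'an-type theorem on chords of a convex polygon. \emph{J. Combin. Theory Ser. B}, 56:9--15, 1992.

\bibitem{CLS} C.~Ceballos, J.-P.~Labb\'e, and C.~Stump. Subword complexes, cluster complexes, and generalized multi-associahedra. \emph{J. Algebraic Combin.}, 39:17--51, 2014.

\bibitem{CPSgeometry} C.~Ceballos, A.~Padrol, and C.~Sarmiento. Geometry of $\nu$-Tamari lattices in types $A$ and $B$. \emph{Trans. Amer. Math. Soc.}, 371:2575--2622, 2019.

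\bibitem{CPS} C.~Ceballos, A.~Padrol, and C.~Sarmiento. The $\nu$-Tamari lattice via $\nu$-trees, $\nu$-bracket vectors, and subword complexes. \emph{Electron. J. Combin.}, 27(1), 2020. arXiv:1805.03566.

\bibitem{CrespoSantos} L.~Crespo Ruiz and F.~Santos. Realizations of multiassociahedra via rigidity. arXiv:2212.14265.

\bibitem{DKM} A.~Dress, J.~H.~Koolen, and V.~Moulton. On line arrangements in the hyperbolic plane. \emph{European J. Combin.}, 23:549--557, 2002.

\bibitem{Gorsky} M.~Gorsky. Subword complexes and edge subdivisions. \emph{Proc. Steklov Inst. Math.}, 286:114--127, 2014.

\bibitem{Jonsson} J.~Jonsson. Generalized triangulations and diagonal-free subsets of stack polyominoes. \emph{J. Combin. Theory Ser. A}, 112:117--142, 2005.

\bibitem{KnutsonMiller} A.~Knutson and E.~Miller. Subword complexes in Coxeter groups. \emph{Adv. Math.}, 184:161--176, 2004.

\bibitem{Lee} C.~W.~Lee. The associahedron and triangulations of the $n$-gon. \emph{European J. Combin.}, 10:551--560, 1989.

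\bibitem{Li} Z.~Li. Polytopal realization of double root free subword complexes. arXiv:2611.18518, 2026.

\bibitem{Manneville} T.~Manneville. Fan realizations for some 2-associahedra. \emph{Exp. Math.}, 27:377--394, 2018.

\bibitem{Nakamigawa} T.~Nakamigawa. A generalization of diagonal flips in a convex polygon. \emph{Theoret. Comput. Sci.}, 235:271--282, 2000.

\bibitem{Padrol} A.~Padrol. Many neighborly polytopes and oriented matroids. \emph{Discrete Comput. Geom.}, 50:865--902, 2013.

\bibitem{PilaudPocchiola} V.~Pilaud and M.~Pocchiola. Multitriangulations, pseudotriangulations and primitive sorting networks. \emph{Discrete Comput. Geom.}, 48:142--191, 2012.

\bibitem{PilaudSantos} V.~Pilaud and F.~Santos. Multitriangulations as complexes of star polygons. \emph{Discrete Comput. Geom.}, 41:284--317, 2009.

\bibitem{PilaudStump} V.~Pilaud and C.~Stump. Brick polytopes of spherical subword complexes and generalized associahedra. \emph{Adv. Math.}, 276:1--61, 2015.

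\bibitem{SerranoStump} L.~Serrano and C.~Stump. Maximal fillings of moon polyominoes, simplicial complexes, and Schubert polynomials. \emph{Electron. J. Combin.}, 19(1):P16, 2012.

\bibitem{Shemer} I.~Shemer. Neighborly polytopes. \emph{Israel J. Math.}, 43:291--314, 1982.

\bibitem{SollWelker} D.~Soll and V.~Welker. Type-B generalized triangulations and determinantal ideals. \emph{Discrete Math.}, 309:2782--2797, 2009.

\bibitem{Stump} C.~Stump. A new perspective on $k$-triangulations. \emph{J. Combin. Theory Ser. A}, 118:1794--1800, 2011.

\end{thebibliography}

\end{document}
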